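\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\breve{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
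\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\title{A local Fontaine--Mazur theorem for $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We show that a semisimple de Rham representation of $G_K$ with Hodge--Tate weights in $\{0,1\}$ and semisimple Frobenius comes from algebraic geometry if and only if its Frobenius eigenvalues are Weil numbers. There is no restriction on $p$, on the ramification of $K$ or on the dimension, and the representation need not lie in the tensor category generated by abelian varieties. For pure representations we obtain the optimal cohomological degree. The theorem extends to all representations of abelian Hodge--Tate type. It also shows that geometric origin propagates between the fibers of a crystalline local system with weights in $\{0,1\}$ on a smooth projective $\cO_K$-scheme.
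\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$. Lattices in crystalline representations of $G_K$ are now classified by linear algebra. For two consecutive Hodge--Tate weights they are twists of Tate modules of $p$-divisible groups (\cite{Bre}, \cite{Kis}), and in general they are described by prismatic $F$-crystals (\cite{BS}). Over a smooth base the corresponding result is due to Du--Liu--Moon--Shimizu and Guo--Reinecke (\cite{DLMS}, \cite{GR}). In small weights W\"urthen has translated it into the language of filtered crystals with a divided Frobenius (\cite{Wur}). All these categories were modelled on the cohomology of algebraic varieties, but the classifications do not say which of their objects actually occur in cohomology.

We say that a representation of $G_K$ \emph{comes from geometry} if it is a subquotient of a finite sum of representations $H^d(X_{\bar K},\Qpb)(j)$, with $X$ smooth and projective over $K$. Such a representation is de Rham, and the eigenvalues of its Frobenius are Weil numbers (compare \cite{Ber}). Conjecturally its Frobenius is also semisimple. In analogy with the conjecture of Fontaine and Mazur over number fields (\cite{FM}), one may ask whether these conditions are sufficient.

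The classical answer covers the case where the weights lie in $\{0,1\}$ and the eigenvalues are Weil \emph{integers of weight one}. Then the theories of Honda--Tate and Serre--Tate provide an abelian variety; see Volkov \cite{Vol} for a precise result over $\Q_p$. Tensor constructions on abelian varieties do not reach the general case, even for formal groups of height two over $\Z_p$ (Example \ref{example}). Our main theorem removes the restriction on the eigenvalues.

\begin{thm}[Theorem \ref{main}]
Let $V$ be a semisimple de Rham representation of $G_K$ with Hodge--Tate weights in $\{m,m+1\}$ and with semisimple Frobenius.
\begin{enumerate}[(1)]
\item $V$ comes from geometry if and only if its Frobenius eigenvalues are Weil numbers.
\item Assume that the eigenvalues are Weil numbers of the same weight $d\geq 1$. Then $V$ is a subquotient of $H^d(X_{\bar K},\Qpb)$ for some smooth projective $X$ if and only if they are algebraic integers.
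\end{enumerate}
\end{thm}

In (1) the eigenvalues may have different weights, even if $V$ is irreducible. For one-dimensional formal groups both semisimplicity assumptions are automatic.

\begin{cor}[Corollary \ref{formal-groups}]
The Tate module of a one-dimensional formal group of finite height over $\cO_K$ comes from geometry if and only if the roots of the characteristic polynomial of its Frobenius are Weil numbers.
\end{cor}

We extend (1) to all representations of abelian Hodge--Tate type, for example those of K3 type (Theorem \ref{abelian-type}), and we give an application to crystalline local systems (Corollary \ref{families}). We do not settle the question for arbitrary Hodge--Tate weights.

The proof goes as follows. Let $G$ be the $p$-divisible group attached to $V$. Over the completed maximal unramified extension, $G$ is a factor of an abelian scheme $A$. The projection from $A[p^\infty]$ to $G$ does not descend. Modulo $p^N$, however, it is close to a homomorphism $A[p^\infty]\to G\otimes U$ which does descend, where $U$ is an unramified representation whose Frobenius eigenvalues are Weil numbers. We realize $U$ as a fiber of a sheaf $\UU$ with large monodromy on a curve $\cX$ in a product of Shimura varieties. Kummer theory on $A$ then gives a torsor under $T_pG\otimes\UU$ on the reduction modulo $p^N$ of a cover of $\cX$. Finally we attach handles to this cover until the torsor lifts, up to constants along the new loops. The losses in this last step are independent of $N$, and this is where the large monodromy is used.

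Several of the tools have well-known origins. Attaching and smoothing nodes to remove obstructions is familiar from the theory of rational curves (see \cite{GHS}). The first order effect of a handle is classical (\cite[Ch.~III]{Fay}), and the modification of covers by formal patching goes back to Harbater (\cite{Har}). The linear algebra in Lemma \ref{span} is that of the infinitesimal rigidity of complete frameworks.

In \S 3 we construct the coefficient systems, and in \S 4 the torsors modulo $p^N$. Section 5 contains the lifting theorem and the main results.

\section{Preliminaries}

\subsection{Notation}

The prime $p$ is arbitrary. We write $\cO=\cO_K$ and $k=\F_q$ for the ring of integers and the residue field of $K$. We denote by $\cO^{\mathrm{ur}}$ the strict henselization of $\cO$, by $\bO$ its completion and by $\sigma$ the arithmetic Frobenius of $\bar k/k$. To \emph{enlarge} $K$ means to replace it by a finite extension. For an $\cO$-scheme $\cX$ we write $\cX/p^N$ for its reduction modulo $p^N$ and $\fX$ for its $p$-adic completion, with adic generic fiber $\fX_K$. Smooth projective $K$-schemes need not be connected.

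A \emph{Weil number} of weight $d\in\Z$ is an algebraic number $\mu$ such that $q^j\mu$ is an algebraic integer for some $j$, and all complex conjugates of $\mu$ have absolute value $q^{d/2}$. Finitely many Weil numbers always lie in a CM field.

Representations are finite-dimensional over $\Qpb$ or over a finite extension $E$ of $\Q_p$; in the second case, all notions refer to the scalar extension to $\Qpb$. The Hodge--Tate weights of $V$ are the jumps of the filtration on $D_{\mathrm{dR}}(V)$, so that $\Q_p(-1)$ has weight $1$. The \emph{Frobenius} of a semistable $V$ is the linear operator $\varphi^{[k:\F_p]}$ on $D_{\mathrm{st}}(V)$. For a de Rham representation we first enlarge $K$ to make it semistable. All conditions that we impose on the Frobenius are insensitive to enlarging $K$.

\subsection{Preliminaries on Galois representations}

\begin{lem}\label{formal}
\begin{enumerate}[(1)]
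\item Representations coming from geometry are stable under sums, tensor products, duals and subquotients.
\item Let $V$ be irreducible and $K'/K$ finite. If some irreducible constituent of $V|_{G_{K'}}$ is a subquotient of $H^d(X_{\bar K},\Qpb)(j)$ for a smooth projective $K'$-scheme $X$, then the same holds for $V$, with $X$ regarded as a $K$-scheme.
\item Irreducible subquotients of the cohomology with compact supports of any variety over $K$ come from geometry.
\item For $X$ smooth and projective, $H^d(X_{\bar K},\Qpb)$ is de Rham, and its Frobenius eigenvalues are Weil numbers and algebraic integers.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the K\"unneth formula and Poincar\'e duality. In (2), the cohomology of the $K$-scheme $X$ is the induced representation, so Frobenius reciprocity applies. Part (3) follows from excision and resolution of singularities. Part (4) follows from alterations, the semistable comparison theorem, the weight spectral sequence and the crystalline Weil conjectures (\cite{dJ}, \cite{Tsu}, \cite{Mok}, \cite{KM}).
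\end{proof}

\begin{lem}\label{BT}
Let $V$ be a semisimple de Rham representation over $E$ with weights in $\{m,m+1\}$. After enlarging $K$ there is a $p$-divisible group $G$ over $\cO$ with $\cO_E$-action such that $V=(V_pG)^*(-m)$.
\end{lem}
\begin{proof}
We may assume that $V$ is semistable. The slopes of $D_{\mathrm{st}}(V)$ lie in $[m,m+1]$. So the monodromy operator has square zero, and its image has slope $m$. This image is therefore an admissible subobject. By semisimplicity it has a complement, and hence the monodromy operator vanishes. Now apply \cite[Cor.~2.2.6]{Kis} and Tate's full faithfulness theorem (\cite{Tat}) to an $\cO_E$-stable lattice.
\end{proof}

\subsection{Preliminaries on Kummer extensions}

Let $\cG$ be a $p$-divisible group over a $p$-adic formal scheme. A \emph{$\cG$-extension} is an extension $\xi$ of $\Q_p/\Z_p$ by $\cG$. Equivalently, it is a compatible system of $\cG[p^n]$-torsors $\xi_n$. A section $\gamma$ of $\cG$ has a Kummer extension $\kappa(\gamma)$, given by $\kappa(\gamma)_n=[p^n]^{-1}(\gamma)$. The same formula attaches an $A[p^\infty]$-extension to a section of an abelian scheme $A$. These constructions are additive, functorial and compatible with each other.

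\begin{lem}\label{lifts}
Let $R$ be a noetherian, $p$-adically complete and $p$-torsion free ring, let $\cG$ be a formal $p$-divisible group over $R$, and let $N\geq 2$. Every $\cG$-extension over $R/p^N$ lifts to $R$, and lifts have no non-trivial automorphisms. The group $p^N\Lie\cG$ acts simply transitively on the isomorphism classes of lifts, by adding $\kappa(\exp(-))$.
\end{lem}
\begin{proof}
The ideal $p^NR$ has topologically nilpotent divided powers. Hence the exponential identifies $p^N\Lie\cG$ with the kernel of $\cG(R)\to\cG(R/p^N)$. By Grothendieck--Messing theory (\cite{Mes}) we obtain a lift of an extension by lifting its Hodge filtration compatibly with those of $\cG$ and $\Q_p/\Z_p$.

Any two lifts differ by a lift $\cE$ of the split extension. The splitting is a sequence $e_n\in\cE(R/p^N)$ with $e_0=0$ and $pe_{n+1}=e_n$. For each $r\geq N$, the map $\cE(R/p^r)\to\cE(R/p^N)$ is surjective and its kernel is killed by a power of $p$ (\cite[\S 1.1]{Kat}). So the sequence lifts uniquely to a compatible sequence $\tilde e_n\in\cE(R)$. The point $\tilde e_0$ lies in the kernel of $\cG(R)\to\cG(R/p^N)$, and the $\tilde e_n$ identify $\cE$ with the Kummer extension of $-\tilde e_0$. This construction is inverse to $\kappa$ on the kernel, up to sign. An automorphism of a lift is a homomorphism $\Q_p/\Z_p\to\cG$ which vanishes modulo $p^N$, so it is zero.
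\end{proof}

We will also use formal glueing (\cite[Tag 05E5]{stacks}). Let $t$ be a function on a noetherian scheme $Z$, and let $Z'\to Z$ be flat, affine and an isomorphism over $t=0$. Then finite locally free schemes over $Z$ may be glued from their restrictions to $Z'$ and to $Z[1/t]$. The same holds for torsors under a finite locally free group scheme.

\section{Coefficient systems}

\subsection{Definition and the exponential map}

Fix a finite extension $E/\Q_p$. Let $\cS$ be a smooth projective $\cO$-scheme with geometrically connected fibers. The following definition is modelled on the Tate module of a semi-abelian scheme, with $\fS^o$ the ordinary locus and $\fS^g$ the locus of good reduction.

\begin{defn}\label{coeff}
A \emph{coefficient system} on $\cS$ consists of two dense opens $\fS^o,\fS^g$ which cover $\fS$, together with the following data.
\begin{itemize}
\item A constructible $\cO_E$-sheaf $\WW$ on $\cS_K$ with free stalks, which is lisse on $\fS^g_K$. We ask that its stalks at classical points of $(\fS^o\cap\fS^g)_K$ be successive extensions of Tate twists of unramified representations.
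\item A lisse $\cO_E$-sheaf $\UU\neq 0$ on $\fS^o$ with free stalks, and a map $\UU\to\WW$ over $\fS^o_K$ which is injective modulo $p$.
\item A finite locally free $\cO_E\otimes_{\Z_p}\cO_{\cS}$-module $\cU$, and an identification $\cU=\UU\otimes_{\Z_p}\cO_{\fS}$ over $\fS^o$.
\item A linear map $\cU\to\WW\otimes_{\Z_p}\hat\cO^+$ on the pro-\'etale site of $\fS^g_K$, which over $\fS^o\cap\fS^g$ is induced by $\UU\to\WW$.
\end{itemize}
\end{defn}

A non-zero lisse sheaf $\UU$ on $\cS$ with free stalks gives a coefficient system with $\fS^o=\fS^g=\fS$ and $\WW=\UU$. Coefficient systems have external tensor products over $\cO_E$. They may be restricted to smooth closed subschemes with geometrically connected fibers which meet both opens.

Let $G$ be a connected $p$-divisible group over $\cO$ with $\cO_E$-action, and let $T=T_pG$. We put
\[
\cG:=G\otimes_{\cO_E}\UU,\qquad \cL:=\Lie G\otimes_{\cO_E\otimes\cO}\cU .
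\]
Then $\cG$ is a formal $p$-divisible group over $\fS^o$, and $\cL$ is a vector bundle on $\cS$ which extends $\Lie\cG$. Over $\fS^o$ it has a connection $d$ for which $\Lie G\otimes\UU$ is horizontal.

The next lemma extends Kummer torsors beyond $\fS^o$. It uses the description of analytic $p$-divisible groups by Hodge--Tate maps, as in \cite{Far}.

\begin{lem}\label{analytic}
Let $\fV\to\fS^g$ be a morphism of admissible formal schemes, $P\in p^2\Gamma(\fV,\cL)$ and $n\geq 1$. There is a $(T\otimes_{\cO_E}\WW)/p^n$-torsor on $\fV_{\Cp}$ whose restriction to the preimage of $\fS^o$ is the pushout of $\kappa(\exp P)_n$.
\end{lem}
\begin{proof}
Over $\cO_{\Cp}$, Cartier duality gives a homomorphism $G\to T(-1)\otimes_{\Z_p}\mu_{p^\infty}$ which is the identity on Tate modules (\cite[\S 4]{Tat}). Put $\mathbb M=T(-1)\otimes_{\cO_E}\WW$. The derivative of this homomorphism and the last datum of Definition \ref{coeff} give a map $\cL\to\mathbb M\otimes_{\Z_p}\hat\cO^+$. The exponential of the image of $P$ is a section of $\mathbb M\otimes_{\Z_p}(1+\hat\cO^{\circ\circ})$. Its $p^n$-th roots form a torsor under $\mathbb M(1)/p^n$. Over $\fS^o$ this section is the image of $\exp P$ under a homomorphism from $\cG$, and this gives the compatibility.
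\end{proof}

\subsection{Coefficient systems with a prescribed fiber}

For $n\geq1$ and $N'\geq 0$ we consider the lattice
\[
\Lambda_n(N'):=\cO_E\cdot(1,\ldots,1)+p^{N'}\cO_E^n\subset E^n .
\]
It is stable under every diagonal matrix whose entries are congruent to $1$ modulo $p^{N'}$. We need sheaves which have this lattice as a dual fiber, and whose monodromy is nevertheless large modulo $p$.

\begin{prop}\label{unitary}
Let $F$ be a CM field in which all $p$-adic places of its maximal totally real subfield split, and assume that $K$ contains all conjugates of $F$. Let $v\mid p$ and $E=F_v$. Let $B_1,\ldots,B_n$ be abelian schemes over $\cO$ with complex multiplication by $\cO_F$, whose CM types are not all equal, and let $\pi_a\in F$ be the Frobenius of $B_{a,k}$. Assume that the $B_a[v^\infty]$ are all \'etale or all of multiplicative type, and put $\delta=0$ or $\delta=1$ accordingly. Fix $N'$.

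After an unramified extension of $K$, there are a smooth projective $\cO$-scheme $\cS$ with geometrically connected fibers of positive dimension, an abelian scheme $\cB/\cS$ with $\cO_F$-action, and a point $x\in\cS(k)$, such that:
\begin{enumerate}[(1)]
\item $\UU:=(T_v\cB)^*(\delta)$ extends to a lisse sheaf on $\cS$;
\item $\UU_x^*=\Lambda_n(N')$, with $\sigma$ acting by $\diag(q^{-\delta}\pi_a)$;
\item the image of $\pi_1(\cS_{\bar k})$ contains $\SL(\UU_x)$.
\end{enumerate}
\end{prop}
\begin{proof}
As the $p$-adic places split, we may scale an $\cO_F$-linear polarization of each $B_a$ by a totally positive element to make its degree prime to $p$. The Galois module $V_v(\prod B_a)(-\delta)=E^n$ is unramified, and $\sigma$ acts by $\diag(q^{-\delta}\pi_a)$. After an unramified extension, $\Lambda_n(N')$ is stable. Change $\prod B_a$ by a quasi-isogeny so that $T_v(-\delta)$ becomes this lattice and $T_{\bar v}$ becomes the dual lattice for the polarization. We get an abelian scheme $B$ with a polarization of degree prime to $p$. After a further unramified extension it has a full level structure of some level $\geq 3$ prime to $p$.

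Consider the splitting model of Pappas and Rapoport for the unitary moduli problem with the signature, degree and level of $B$. It is quasi-projective over $\cO$. For each $w\mid p$ the polarization identifies the $\bar w$-part with the dual of the $w$-part, so no isotropy condition enters the deformation theory. Hence, for every $p$, the model is \'etale locally an iterated Grassmann bundle, and so it is smooth (\cite{PR}; see also \cite{BH}).

The model is also proper. Indeed, take a characteristic zero point with semi-abelian reduction over a complete trait. The character group of the toric part is an $\cO_F$-module, and the torus lifts to the formal completion. If it were non-zero, every embedding of $F$ would occur in the Lie algebra. But the embeddings inducing $v$ (if $\delta=0$) or $\bar v$ (if $\delta=1$) do not occur.

Let $\cS$ be the connected component through the $\cO$-point $B$, and let $x$ be the reduction of this point. For dimension reasons, $\cB[v^\infty]$ is \'etale or multiplicative on all of $\cS$. This gives (1) and (2). Over $\mathbb C$, the monodromy group of $\cB$ contains the stabilizer of the lattice and the level structure in the special unitary group of $H_1(B,\Q)$. Since the CM types are not all equal, this group is non-compact at infinity. So the fibers of $\cS$ have positive dimension, and by strong approximation the image of $\pi_1(\cS_{\bar K})$ contains $\SL(\UU_x)$. This action factors through $\pi_1(\cS_{\bar k})$, which proves (3).
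\end{proof}

The sheaves just constructed are pure. To combine different weights we use a boundary point of the Siegel threefold. Fix an ordinary elliptic curve $Z$ over $k$, and let $\lambda\in\Z_p^\times$ be the unit root of its Frobenius. It is a Weil number of weight one.

\begin{prop}\label{siegel}
Fix $N$ and $N'$. After an unramified extension of $K$, there are a smooth projective curve $\cS$ over $\cO$, a coefficient system on it and a point $x\in\fS^o(k)$, such that:
\begin{enumerate}[(1)]
\item on a dense open subset of $\cS_K$ we have $\WW=R^1\pi_*\cO_E$ for an abelian scheme $\pi$;
\item $\UU_x^*=\Lambda_2(N')$, with $\sigma$ acting by $\diag(1,\lambda)$;
\item in a suitable basis, the geometric monodromy group of $\UU/p^N$ contains $\SL_2(\Z/p^N)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $E=\Q_p$. Let $\bar{\cA}$ be a smooth projective toroidal compactification of the moduli space of principally polarized abelian surfaces, with a full level structure of level $\geq 3$ prime to $p$. It carries a semi-abelian scheme $\cB$ (\cite[IV.6.7, V.5.8]{FC}). Take as opens the locus where the formal group $\hat\cB$ is of multiplicative type and the locus where $\cB$ is abelian. Put
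\[
\WW=T_p\cB(-1),\qquad \UU=\Hom(\mu_{p^\infty},\hat\cB),\qquad \cU=\Lie\cB ,
\]
and use the Hodge--Tate map $\Lie\cB\to T_p\cB(-1)\otimes\hat\cO^+$. This satisfies Definition \ref{coeff}, except that the two opens miss a closed subset of codimension two in the special fiber. The geometric monodromy group of $\UU$ is $\mathrm{GL}_2(\Z_p)$ (\cite[V.7]{FC}).

Over $\bar k$ identify $\hat Z$ with $\hat{\mathbb G}_m$, and embed $\mu_{p^{N'}}$ into $\mathbb G_m\times Z$ by $\zeta\mapsto(\zeta,\zeta^{-1})$. The quotient is an extension of an elliptic curve by $\mathbb G_m$, so it is the fiber of $\cB$ at a boundary point $x$. The character group of its formal group consists of the pairs in $\Z_p^2$ which are congruent modulo $p^{N'}$. After extending $k$, this gives (2).

In the component of $\bar{\cA}_{\bar k}$ containing $x$, take a general complete intersection curve of large degree through $x$. By Bertini's theorems it is smooth, it is not contained in the boundary, and it avoids the subset of codimension two. Moreover, the irreducible cover trivializing $\UU/p^N$ remains irreducible over it. Lifting its equations gives $\cS$.
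\end{proof}

\section{Approximate solutions}

\subsection{Solutions on a cover}\label{sec-sol}

Let $G$ be a connected $p$-divisible group with $\cO_E$-action. Let $\cX$ be a smooth projective curve over $\cO$ with a coefficient system, let $\Omega=\Omega^1_{\cX/\cO}$, and let $x_0\in\fX^o(k)$. Let $\cC$ be a flat projective $\cO$-scheme of relative dimension one, and let $f:\cC\to\cX$ be a morphism whose completion is finite \'etale over $\fX^*:=\fX^o\setminus\{x_0\}$. We allow $f$ to contract curves.

\begin{defn}
A \emph{solution} on an open $\fV\subset\fC$ consists of a $\cG$-extension $\xi$ on $\fV\cap f^{-1}(\fX^o)$, a section $P$ of $p^2f^*\cL$ on $\fV\setminus f^{-1}(x_0)$, and an isomorphism $\xi\cong\kappa(\exp P)$ over $\fX^*$. A \emph{solution modulo $p^N$} consists of the same data on $\fV/p^N$.
\end{defn}

By Lemma \ref{lifts}, for $N\geq2$ the local lifts of a solution modulo $p^N$ form a torsor under the sheaf $p^Nf^*\cL$.

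\begin{defn}\label{approx}
Let $c\geq1$ and $N=5c+2$. An \emph{approximate solution} for $G$ with \emph{loss} $c$ consists of data $(\cX,x_0,f)$ as above, a solution $(\xi,P)$ modulo $p^N$ on all of $\fC$, and an effective relative Cartier divisor $D\subset\cX$, such that the following conditions hold.
\begin{enumerate}[(a)]
\item $p^cR^1f_*\cO_{\cC}=0$.
\item \'Etale locally on $\cX/p^N$, for every section $l$ of $\cL\otimes\Omega(-D)$ there is a section $b$ of $(f_*\cO_{\cC})/p^N$ such that $p^cl=\Tr_f(b\,dP)$ over $\fX^*$.
\item $\Hom(\cL(-D),\cL^*)=0$ on $\cX_{\bar k}$.
\end{enumerate}
\end{defn}

In (b), the section $b$ has to be regular also at the points outside $\fX^*$.

\subsection{An abelian scheme over the maximal unramified extension}\label{sec-ab}

For the rest of this section, let $V=(V_pG)^*(-m)$ be as in Lemma \ref{BT}, with semisimple Frobenius. We do not yet assume that $G$ is connected. We assume that the Frobenius eigenvalues of $V$, listed with multiplicity, have the form
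\begin{equation}\label{shape}
\mu_a=\lambda^{e_a}\mu'_a,\qquad a=1,\ldots,n .
\end{equation}
Here $\lambda$ is as in Proposition \ref{siegel}, the $e_a$ are integers with minimum $0$, and the $\mu'_a$ are algebraic integers and Weil numbers of the same weight $d\geq1$. We also assume $0\leq m\leq d-1$, and we put $e=\max e_a$.

\begin{lem}\label{CM}
After enlarging $K$ and $E$, there are $F$ and $v$ as in Proposition \ref{unitary}, and abelian schemes $B_{a,i}$ over $\cO$ with complex multiplication by $\cO_F$, for $1\leq a\leq n$ and $0\leq i\leq d-1$, with the following properties.
\begin{enumerate}[(1)]
\item Their Frobenii satisfy $\mu'_a=\prod_{i=0}^{d-1}\pi_{a,i}$ in $E=F_v$.
\item $B_{a,i}[v^\infty]$ is multiplicative for $1\leq i\leq m$ and \'etale for $i>m$.
\item For each $i\geq1$ the list $B_{1,i},\ldots,B_{n,i}$ extends to a list of length $n+2$ to which Proposition \ref{unitary} applies.
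\end{enumerate}
\end{lem}
\begin{proof}
Choose a CM field $F\subset\Qpb$ containing the $\mu'_a$, and let $v$ be the induced place. For $w\mid p$ put $s_a(w)=\ord_w(\mu'_a)/\ord_w(q)$. Then $0\leq s_a(w)\leq d$ and $s_a(w)+s_a(\bar w)=d$. Also $s_a(v)-m\in[0,1]$, since it is a slope of $G$.

Compose $F$ with an imaginary quadratic field in which $p$ splits, and with totally real fields with suitable completions at $p$. Then we may assume that the splitting condition holds, that there is a $p$-adic place $w_0\neq v,\bar v$, that $V$ is defined over $F_v$, and that all $s_a(w)[F_w:\Q_p]/d$ are integers. For $w\neq v,\bar v$ put $s_{a,i}(w)=s_a(w)/d$. Further put
\[
s_{a,0}(v)=s_a(v)-m,\qquad s_{a,i}(v)=1\ \ (1\leq i\leq m),\qquad s_{a,i}(v)=0\ \ (i>m),
\]
and $s_{a,i}(\bar v)=1-s_{a,i}(v)$.

Choose a CM type which contains exactly $s_{a,i}(w)[F_w:\Q_p]$ of the embeddings inducing $w$, for each $w\mid p$. After enlarging $K$ there is an abelian scheme $B_{a,i}$ of this type. By the formula of Shimura and Taniyama (\cite{Tat2}), $\ord_w(\pi_{a,i})/\ord_w(q)=s_{a,i}(w)$. So $\mu_a'/\prod_i\pi_{a,i}$ has absolute value one at every place. It is a root of unity, and it becomes $1$ after enlarging $K$. This gives (1) and (2). For (3), add two CM types with the same slope at $v$ and with slopes $0$ and $1$ at $w_0$.
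\end{proof}

\begin{lem}\label{abelian}
There is an abelian scheme $A$ over $\bO$ with a split surjection $\beta:A[p^\infty]\to G_{\bO}$, with the following property. After an unramified extension of $K$, the special fiber of $A$ has a model over $k$, and $\beta_{\bar k}=\sum_{a=1}^n\beta_a$ in the $E$-vector space $\Hom(A_{\bar k}[p^\infty],G_{\bar k})[1/p]$, where
\begin{equation}\label{eigen}
\sigma(\beta_a)=\lambda^{e_a}q^{-m}\prod_{i=1}^{d-1}\pi_{a,i}\cdot\beta_a .
\end{equation}
If $d=1$ and $e=0$, then $A$ and $\beta$ are defined over $\cO$.
\end{lem}
\begin{proof}
Put $B=\prod_aB_{a,0}$. As Frobenius is semisimple, $G_k$ is isogenous to a product of groups on which its Frobenius $\pi_G$ acts by the scalars $q^{-m}\mu_a\in E$. The factor belonging to $\mu_a$ is isoclinic of slope $s_{a,0}(v)$, and so is $B_{a,0}[v^\infty]$. By the theorems of Dieudonn\'e--Manin and Skolem--Noether, there is an $E$-linear quasi-isogeny $B_{\bar k}[v^\infty]\to G_{\bar k}$ which maps the $a$-th factor into the factor belonging to $\mu_a$. Let $\beta_a$ be its $a$-th component.

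For a quasi-homomorphism $\gamma$ over $\bar k$ between groups $H,H'$ defined over $k$, one has $\sigma(\gamma)=\pi_{H'}\gamma\pi_H^{-1}$. So $\sigma(\beta_a)=q^{-m}\mu_a\pi_{a,0}^{-1}\beta_a$, which is \eqref{eigen}.

Give $B$ a polarization of degree prime to $p$. Change $B_{\bar k}$ by a quasi-isogeny so that its $v$-part becomes $G_{\bar k}$ and its $\bar v$-part becomes the Cartier dual $G^\vee_{\bar k}$. Lift these two parts to $G_{\bO}$ and $G^\vee_{\bO}$, and lift the other parts to those of $B$. The polarization lifts, so the Serre--Tate theorem gives $A$. If $d=1$ and $e=0$, the $\beta_a$ are invariant under $\sigma$ and the whole construction takes place over $\cO$.
\end{proof}

From now on $G$ is connected, and we only make unramified extensions of $K$.

\begin{constr}\label{curve}
For each vector in a basis of $\Lie A[1/p]$, choose a smooth projective curve $Y_0$ over $\bO[1/p]$ and a map $Y_0\to A$, which sends a rational point $y$ to the origin with this tangent direction. Choose a function $h_0$ on $Y_0$ whose only zero is $y$. We take it of order $r$ prime to $p$, and with leading coefficient $1$ in some local parameter. The normalization of the cover $h^r=h_0$ has $r$ rational points over $h=0$. At each of them it is \'etale over $Y_0$, and $h$ is a local parameter.

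Let $Y$ be the disjoint union of these covers, with its maps $\alpha:Y\to A$ and $h:Y\to\PP^1$. Divide $h$ by a large power of $p$. Then $\{|h|\leq1\}$ is a disjoint union of closed unit discs, indexed by $i\in I$. On each of them, $\alpha$ is the exponential of a series in $p^2h\cdot\Lie A\otimes\bO\langle h\rangle$. So on the $i$-th disc
\[
\beta\circ\alpha=\exp\phi_i(h),\qquad \phi_i\in p^2h\cdot\Lie G\otimes\bO\langle h\rangle .
\]
The vectors $\phi_i'(0)$ span $\Lie G\otimes\bO[1/p]$. Dividing $h$ further, we may assume that the $\phi_i'$ span at every point of the closed unit disc.

Let $\cY$ be the normalization of $A\times\PP^1_{\bO}$ in $Y$. It is flat and projective over $\bO$. Over the formal affine line it is a disjoint union of copies of that line, indexed by $I$. As $h$ is finite on the generic fiber, we may choose $c\geq1$ such that
\begin{equation}\label{loss}
p^cR^1h_*\cO_{\cY}=0,\qquad p^c\Lie G\subset\sum_{i\in I}\bO\langle h\rangle\,\phi_i' .
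\end{equation}
\end{constr}

The constant $c$ is now fixed, before any coefficient system has been chosen.

\subsection{Existence of approximate solutions}

\begin{prop}\label{existence}
In the situation of \S\ref{sec-ab}, assume that $G$ is connected and $d\geq2$. After an unramified extension of $K$, there is an approximate solution for $G$ with the following property. Over a dense open subset of $\cX_K$, the sheaf $\WW[1/p](-m)$ is a direct summand of $R^{d-1+e}\pi_*E$ for an abelian scheme $\pi$. If $e=0$, this holds over all of $\cX_K$.
\end{prop}
\begin{proof}
Let $c$ be as in \eqref{loss} and $N=5c+2$. By Drinfeld's rigidity lemma (\cite[Lemma 1.1.3]{Kat}) there is $N'\geq N$ such that all $p^{N'-N}\beta_a$ lift to homomorphisms over $\bO/p^N$. We make unramified extensions of $K$ without further mention.

\medskip\noindent\emph{Step 1: the coefficient system.}
For $1\leq i\leq d-1$, apply Proposition \ref{unitary} to the $i$-th list of Lemma \ref{CM}(3). This gives $(\cS_i,\UU_i,x_i)$ of rank $n+2\geq3$. For $d\leq i\leq d-1+e$, take a copy of the system of Proposition \ref{siegel}. Equip $\cS=\prod\cS_i$ with the external tensor product. It has the required relation to abelian schemes. Put $x_0=(x_i)$ and $U=\UU_{x_0}$.

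We write elements of $\UU_{i,x_i}^*$ as functions $g_i$ on an index set. Put $\iota_i(a)=a$ for $i\leq d-1$. For $i=d-1+j$, put $\iota_i(a)=2$ if $j\leq e_a$, and $\iota_i(a)=1$ otherwise. Define linear maps on $U^*$ by
\[
u_0(\otimes g_i)=\prod_ig_i(1),\qquad \psi(\otimes g_i)=\sum_{a=1}^n\Big(\prod_ig_i(\iota_i(a))\Big)\beta_a .
\]
The element $u_0\in U$ is a tensor product of primitive vectors. By \eqref{eigen} and the descriptions of the fibers $\UU_{i,x_i}^*$, the map $\psi$ commutes with $\sigma$. The values of each $g_i$ are congruent modulo $p^{N'}$, so $\psi-\beta\otimes u_0$ takes values in $p^{N'}\sum_a\cO_E\beta_a$. Hence $\psi$ defines a homomorphism over $\bO/p^N$, and
\begin{equation}\label{psi}
\psi:A[p^\infty]\to G\otimes_{\cO_E}U,\qquad \psi=\beta\otimes u_0+p^N\psi'
\end{equation}
for another homomorphism $\psi'$ over $\bO/p^N$.

The abelian scheme $A/p^N$ descends to $\cO/p^N$, compatibly with the given model over $k$. By rigidity $\psi$ is Galois invariant, since it is so on the special fiber. Hence $\psi$ descends to $\cO/p^N$.

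\medskip\noindent\emph{Step 2: the base curve.}
There are finite flat covers $\tilde\cS_i\to\cS_i$, with $\tilde\cS_i$ smooth with geometrically connected fibers, which over $\fS_i^o$ are the Galois \'etale covers trivializing $\UU_i/p^N$. For $i\leq d-1$ this is clear. For $i\geq d$, extend the cover to a separable map of smooth projective curves over $k$. This map lifts, because the obstruction lies in the first cohomology of its normal sheaf, which has finite support.

Put $\tilde\cS=\prod\tilde\cS_i$, and choose a $k$-point $\tilde x_0$ over $x_0$. Let $u$ be the section of $\UU/p^N$ on the preimage of $\fS^o$ with value $u_0$ at $\tilde x_0$. On a geometric fiber of the cover, the values of $u$ run through the monodromy orbit of $u_0$. By part (3) of Propositions \ref{unitary} and \ref{siegel}, they generate $\UU/p^N$ over $\cO_E$. Each value is taken more than once, since $u_0$ has a non-trivial stabilizer.

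Choose sections through the points of $\fS_i\setminus\fS_i^o$ for $i\geq d$, and let $D_0$ be the sum of their pullbacks to $\cS$. If $J$ is the ideal of a large multiple of $D_0$ on $\tilde\cS$, then $Ju$ consists of regular sections of $\cU/p^N$. The $\cO_E\otimes\cO_{\cS}$-submodule of $\cU/p^N$ generated by $\Tr(Ju)$ is everything over $\fS^o$. So there is a multiple $D$ of $D_0$ such that
\begin{equation}\label{trace}
\cU(-D)/p^N\subset\cO_E\cdot\Tr_{\tilde\cS/\cS}(Ju).
\end{equation}

We claim that $\Hom(\cL(-D),\cL^*)=0$ on $\cS_{\bar k}$. It suffices to check this on the slices $\cS_{1,\bar k}\times\{\mathrm{pt}\}$. There $\cO(D)$ is trivial, and $\cL$ is a successive extension of the bundles attached to the representations $\UU_1\otimes_{\cO_E,\tau}\bar k$, for homomorphisms $\tau:\cO_E\to\bar k$. On a projective variety, maps between bundles attached to representations of a finite Galois group are given by equivariant maps. In $\SL_{n+2}$ the stabilizer of a basis vector fixes no non-zero covector, as $n+2\geq3$. So none of these representations maps non-trivially to the dual of another, and the claim follows.

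Now cut $\cS_{\bar k}$ by general hypersurfaces of large degree through $x_0$, transversal to the strata of $D_0$, until a curve remains. The vanishing just proved persists by the lemma of Enriques--Severi--Zariski. Lifting the equations gives a smooth projective curve $\cX$ with a coefficient system, which satisfies condition (c).

The curve $\tilde\cX=\cX\times_{\cS}\tilde\cS$ is smooth by transversality. Its fibers are geometrically connected, being intersections of ample divisors. The inclusion \eqref{trace} restricts to $\cX$, since the trace commutes with base change.

\medskip\noindent\emph{Step 3: the cover.}
Lift $\tilde x_0$ to a section $\infty$ of $\tilde\cX$, and let $R$ be the ring of functions on $\tilde\cX\setminus\infty$. We regard $J$ as an ideal of $R$. Call $s\in R$ \emph{monic} if it has a pole of the same positive order along $\infty$ on both fibers. Such a function defines a finite flat map $\tilde\cX\to\PP^1$. By Riemann--Roch, every element of $J$ is a difference of two monic elements of $J$. Since $s\,dg=d(gs)-g\,ds$, we can choose finitely many monic $s_j\in J$ with
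\begin{equation}\label{ds}
J\,\Omega^1_{R/\cO}\subset\sum_jR\,ds_j .
\end{equation}

Apply Greenberg's theorem (\cite{Gre}) to a Hilbert scheme. It gives a flat projective $\cO$-scheme $\cY'$ with a map $h':\cY'\to\PP^1$, which is congruent to $(\cY,h)$ modulo $p^N$. The reductions of $\alpha$ and of the $\phi_i$ modulo $p^N$ descend as well. The top direct image $R^1h'_*$ commutes with base change. So $p^cR^1h'_*\cO_{\cY'}$ is contained in $p^NR^1h'_*\cO_{\cY'}$, and it vanishes by Nakayama's lemma. We define
\[
\cC=\coprod_j\cY'\times_{\PP^1,s_j}\tilde\cX\ \longrightarrow\ \tilde\cX\ \longrightarrow\ \cX
\]
and call the composite $f$. Condition (a) holds by flat base change. Over the complement of $\tilde x_0$, the formal scheme $\fC$ is a disjoint union of copies of $\tilde\fX\setminus\{\tilde x_0\}$, indexed by the pairs $(i,j)$. In particular $f$ is finite \'etale over $\fX^*$.

\medskip\noindent\emph{Step 4: the solution.}
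We work modulo $p^N$. On the copy $(i,j)$ put
\[
P=\phi_i(s_j)\otimes u .
\]
This is a regular section of $p^2\cL$, because $\phi_i$ is divisible by $p^2h$ and $s_j\in J$. Where $\cG$ is defined, we take $\xi=\kappa(\exp P)$ on these copies.

Let $(\cO/p^N)[[t]]$ be the completion of $\tilde\cX/p^N$ along $\infty$. Over this ring $\cG=G\otimes_{\cO_E}U$. On the base change of $\cC$ to this ring we take $\xi=\psi_*\kappa(\alpha)$. After inverting $t$, the section $\alpha$ becomes an exponential. So it is a point of $A[p^\infty]$ which is killed by $p^N$, and \eqref{psi} gives
\[
\psi(\alpha)=\beta(\alpha)\otimes u_0=\exp P .
\]
The two outer terms are defined over $\cO/p^N$, and they agree there by faithful flatness. So the two extensions agree on the overlap. Formal glueing gives a solution modulo $p^N$ on $\fC$.

It remains to check (b). On the copy $(i,j)$ we have $dP=\phi_i'(s_j)\otimes u\,ds_j$. Let $l\in\Lie G$, let $g$ be a local section of $J$, and let $\omega$ be a local section of $\Omega$. By \eqref{loss} and \eqref{ds}, away from $\tilde x_0$ there are regular functions $b_{ij}$ with
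\[
p^c\,l\otimes gu\otimes\omega=\sum_{i,j}b_{ij}\,\phi_i'(s_j)\otimes u\,ds_j .
\]
Taking traces and using \eqref{trace} proves (b) near every point other than $x_0$. \'Etale locally near $x_0$, the cover $\tilde\cX\to\cX$ splits and $J$ is the unit ideal. There we take for $g$ the idempotents of the sheets not containing $\tilde x_0$, and we put $b=0$ over the remaining sheet. The values of $u$ on the sheets used still generate $\UU/p^N$, so (b) holds at $x_0$ as well.
\end{proof}

\section{$p$-divisible groups and \'etale cohomology}

\subsection{The main theorem}

The following lifting result will be proved in \S\ref{sec-handles}.

\begin{prop}\label{lifting}
Let $G$ be a connected $p$-divisible group with $\cO_E$-action which is not of multiplicative type. Assume that $V_pG$ is irreducible over $E$ on every open subgroup of $G_K$, and that $G$ has an approximate solution. Then, after an unramified extension of $K$, there is a smooth projective curve $C$ with a finite map to $\cX_K$, such that $(V_pG)^*$ is a subquotient of $H^1(C_{\bar K},\WW)[1/p]$.
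\end{prop}

\begin{thm}\label{main}
Let $V$ be a semisimple de Rham representation of $G_K$ with Hodge--Tate weights in $\{m,m+1\}$ and with semisimple Frobenius.
\begin{enumerate}[(1)]
\item $V$ comes from geometry if and only if its Frobenius eigenvalues are Weil numbers.
\item Assume that the eigenvalues are Weil numbers of the same weight $d\geq 1$. Then $V$ is a subquotient of $H^d(X_{\bar K},\Qpb)$ for some smooth projective $K$-scheme $X$ if and only if they are algebraic integers.
\end{enumerate}
\end{thm}
\begin{proof}
The conditions are necessary by Lemma \ref{formal}(4). For the converse, Lemma \ref{formal}(2) allows us to enlarge $K$ and to pass to irreducible constituents. So we may assume that $V$ is absolutely irreducible on every open subgroup.

In case (2), the eigenvalues have the form \eqref{shape} with $e=0$. In case (1), let $d$ be the smallest weight of an eigenvalue, and let $d+e_a$ be the weight of $\mu_a$. After a Tate twist we have $d\geq2$, and the numbers $\mu'_a=\lambda^{-e_a}\mu_a$ are integral. In both cases the slopes of $V$ lie in $[0,d]$. The average slope is the average Hodge--Tate weight, so we may choose $m$ with $0\leq m\leq d-1$. By Lemma \ref{BT} we are then in the situation of \S\ref{sec-ab}.

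Suppose that $G$ is \'etale or multiplicative. Then $V$ is a Tate twist of an unramified character. So is $\bigotimes_{i=0}^{d-1}(V_vB_{1,i})^*$, and by Lemma \ref{CM} the two have the same Frobenius. They are therefore isomorphic, and $V$ occurs in $H^d$ of $\prod_iB_{1,i}$. If $d=1$, then $V$ occurs in $H^1$ of an abelian variety by Lemma \ref{abelian}.

In the remaining cases $d\geq2$, and $G$ is connected by irreducibility. Propositions \ref{existence} and \ref{lifting} show that $V$ is a subquotient of $H^1(C_{\bar K},\WW(-m))[1/p]$. The Leray spectral sequence of an abelian scheme degenerates, as multiplication by an integer acts on its rows by different scalars. If $e=0$, it follows that $V$ is a subquotient of $H^d$ of an abelian scheme over $C$, which is smooth and projective. This proves (2).

In general, let $C^\circ\subset C$ be a dense open over which the abelian scheme is defined. The map $H^1_c(C^\circ_{\bar K},\WW)\to H^1(C_{\bar K},\WW)$ is surjective. So $V$ is a subquotient of the cohomology with compact supports of this abelian scheme, and Lemma \ref{formal}(3) proves (1).
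\end{proof}

\subsection{Attaching handles}\label{sec-handles}

We now prove Proposition \ref{lifting}. Fix an approximate solution with loss $c$, and keep the notation of Definition \ref{approx}. Put
\[
\cC^+=\cC\sqcup\cC\sqcup\cX ,
\]
and equip its three parts with the solutions $(\xi,P)$, $(-\xi,-P)$ and $0$. We keep the letters $f$ and $P$ for $\cC^+$. The sheet given by the third part is called the \emph{zero sheet}.

As $\cX$ is normal, there is a trace map $f_*\cO_{\cC^+}\to\cO_{\cX}$. Let $\cF$ be its kernel. Forgetting the zero sheet identifies $\cF$ with $(f_*\cO_{\cC})^{\oplus2}$. We put
\[
M=H^1(\cX,\cF\otimes\cL)/p^{2c+1}.
\]

A \emph{handle} consists of a section $x\in\fX^*(\cO)$ over which $f$ splits, a parameter $t$ along $x$, and two distinct sheets $y,y'$ of $\cC^+$ over $x$. Write $\mathbf e_y$ for the idempotent of a sheet. The \emph{class} of the handle is the element of $M$ defined by the principal part
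\begin{equation}\label{class}
t^{-1}\,\frac{d(P_y-P_{y'})}{dt}(x)\cdot(\mathbf e_{y'}-\mathbf e_y).
\end{equation}

\begin{lem}\label{span}
After an unramified extension of $K$, there is a non-empty finite set of handles, lying over pairwise distinct closed points, whose classes generate a submodule containing $p^{2c}M$.
\end{lem}
\begin{proof}
We may work over $\cO^{\mathrm{ur}}$. Put $\bar\cO=\cO^{\mathrm{ur}}/p^{2c+1}$. Among all non-empty finite sets of handles over distinct closed points, choose one which generates a maximal submodule $M'$. Then $M'$ contains the class of every handle over any other closed point. The ring $\bar\cO$ is self-injective. So it suffices to show that every linear form $\eta:M\to\bar\cO$ which vanishes on $M'$ is killed by $p^{2c}$.

By Serre duality, $\eta$ is a homomorphism $\cF\otimes\cL\to\Omega$ on $\cX_{\bar\cO}$, and it acts on principal parts by residues. Over the strict henselization of $\cX_{\bar\cO}$ at its generic point, the cover $f$ splits. For each sheet $y$ we get elements
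\[
\tau_y=dP_y\in\cL\otimes\Omega,\qquad \eta_y\in\cL^*\otimes\Omega ,
\]
where both are $0$ for the zero sheet. Up to sign, the value of $\eta$ on \eqref{class} is the value at $x$ of $\langle\tau_y-\tau_{y'},\eta_y-\eta_{y'}\rangle/dt^2$. A function on a smooth $\bar\cO$-scheme which vanishes at all $\bar\cO$-points is zero. Applying this to an open part of $\cC^+\times_{\cX}\cC^+$, we get
\[
\langle\tau_y-\tau_{y'},\eta_y-\eta_{y'}\rangle=0\quad\text{for all }y,y'.
\]
Taking the zero sheet for $y'$ gives $\langle\tau_y,\eta_y\rangle=0$. Hence
\begin{equation}\label{skew}
\langle\tau_y,\eta_{y'}\rangle=-\langle\tau_{y'},\eta_y\rangle\quad\text{for all }y,y'.
\end{equation}

By condition (b), for every generic section $l$ of $\cL\otimes\Omega$ we may write $p^cl=\sum_yb_y\tau_y$. Define
\[
Q(l)=p^c\sum_yb_y\eta_y\in\cL^*\otimes\Omega .
\]
This does not depend on the choice of the $b_y$. Indeed, if $\sum b_y\tau_y=0$, then \eqref{skew} shows that $\sum b_y\eta_y$ pairs to zero with every $\tau_{y'}$, so it is killed by $p^c$. Thus $Q$ is a canonical linear map, and it descends to the generic point.

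Let $l$ be a section of $\cL\otimes\Omega(-D)$ near an arbitrary closed point. By (b) we may take the $b_y$ to be the components of a regular section $b$ of $\cF$. Then $Q(l)=p^c\eta(b\otimes-)$ is regular. So $Q$ is a homomorphism $\cL\otimes\Omega(-D)\to\cL^*\otimes\Omega$ on all of $\cX_{\bar\cO}$. By condition (c) and d\'evissage, $Q=0$.

Therefore $p^{2c}\eta_y=Q(\tau_y)=0$ for all $y$. As $\cX_{\bar\cO}$ has no embedded points, $p^{2c}\eta=0$.
\end{proof}

Fix such a set of handles, and let $\Sigma$ be the set of their sections. Let $\fX'\subset\fX$ be the complement of the corresponding closed points. It is affine. For $x\in\Sigma$ the group $\cG$ is constant over $\cO[[t]]$, so that $\cL=L_x[[t]]$ there. Write $\cO\{\{t\}\}$ for the $p$-adic completion of $\cO((t))$. We consider the following $p$-adically complete modules.
\begin{itemize}
\item $\cR$ consists of the families $g_{x,y}\in L_x\otimes\cO\{\{t\}\}$, indexed by $x\in\Sigma$ and the sheets $y$ over $x$, with $\sum_yg_{x,y}=0$ for each $x$.
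\item $\cR^+\subset\cR$ consists of the families of power series.
\item $\cA=\Gamma(\fX',\cF\otimes\cL)$, which maps to $\cR$ by Laurent expansion.
\end{itemize}
Then $M=\cR/(\cR^++\cA+p^{2c+1}\cR)$.

\begin{constr}\label{handle}
Let $(x,y,y')$ be one of our handles and $z_x\in p\cO$. The polynomial $w^2-tw+z_x$ has the roots $\varepsilon(z_x)$ and $t-\varepsilon(z_x)$ in $\cO\{\{t\}\}$, where
\[
\varepsilon(z)=zt^{-1}+z^2t^{-3}+2z^3t^{-5}+\cdots\in\Z[t^{-1}][[z]].
\]
So the algebra $H_x=\cO[[t]][w]/(w^2-tw+z_x)$ splits over $\cO\{\{t\}\}$. We identify the factor $w=t-\varepsilon$ with the sheet $y$, and the factor $w=\varepsilon$ with the sheet $y'$.

For $z=(z_x)_{x\in\Sigma}$, replace the two sheets $y,y'$ over $\cO[[t]]$ by $H_x$, for every $x\in\Sigma$. Formal glueing modulo each power of $p$ yields a proper flat formal curve $\fC_z\to\fX$, which equals $\fC^+$ over $\fX'$.

For $g\in\cR^+$ write $g_{x,y}-g_{x,y'}=\gamma_x(g)+t\,\partial_x(g)$, with $\gamma_x(g)\in L_x$ and $\partial_x(g)\in L_x[[t]]$. Put
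\[
\iota_z(g)=g+\sum_{x\in\Sigma}\varepsilon(z_x)\,\partial_x(g)\,(\mathbf e_{y'}-\mathbf e_y)\in\cR .
\]
The element
\begin{equation}\label{function}
g_{x,y'}+w\,\partial_x(g)\in L_x\otimes H_x
\end{equation}
has the expansion $\iota_z(g)_{x,y'}$ on the sheet $y'$, and the expansion $\iota_z(g)_{x,y}-\gamma_x(g)$ on the sheet $y$. Thus $\iota_z(g)$ extends over the handles up to the constants $\gamma_x(g)$.
\end{constr}

\begin{lem}\label{newton}
There are a solution $(\xi',P')$ on the part of $\fC^+$ over $\fX'$, an element $g\in p^2\cR^+$ and $z\in(p\cO)^\Sigma$, such that the expansion of $P'$ is $\iota_z(g)$, and $P'\equiv P$ modulo $p^{2c+2}$.
\end{lem}
\begin{proof}
The obstruction to lifting $(\xi,P)$ over $\fX'$ lies in $H^1(\fC|_{\fX'},p^Nf^*\cL)$. Since $\fX'$ is affine, this group is killed by $p^c$, by condition (a) and the theorem on formal functions. So the obstruction dies in $H^1(\fC|_{\fX'},p^{N-c}f^*\cL)$, and the reduction of $(\xi,P)$ modulo $p^{N-c}$ lifts.

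Use this lift, its negative and $0$ on the three parts of $\fC^+$. We get a solution $(\tilde\xi,\tilde P)$ over $\fX'$ with $\tilde P\in\cR$. Choose $g^0\in p^2\cR^+$ lifting the expansion of $P$. Then $\tilde P\equiv g^0$ modulo $p^{N-c}$.

For $\zeta=(a,g,z)\in\cA\times\cR^+\times\cO^\Sigma$ put
\begin{align*}
\Psi(\zeta)&=\tilde P+a-\iota_z(g^0+g) \qquad(\text{defined for }z\equiv0\bmod p),\\
\Psi_1(\zeta)&=a-g-\sum_{x\in\Sigma}z_xt^{-1}\partial_x(g^0)(\mathbf e_{y'}-\mathbf e_y).
\end{align*}
We have $\Psi(0)\in p^{N-c}\cR$. The polar part of the $x$-th summand in $\Psi_1$ is $z_x$ times \eqref{class}. So Lemma \ref{span} says that
\begin{equation}\label{surj}
p^{2c}\cR\subset\operatorname{im}\Psi_1+p^{2c+1}\cR .
\end{equation}
The maps $\partial_x$ are $\cO$-linear, and $\varepsilon$ has integral coefficients. Hence, if $p^r$ divides $\zeta$ and $p^{r'}$ divides $\zeta'$, with $r'\geq r\geq1$, then
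\begin{equation}\label{taylor}
\Psi(\zeta+\zeta')\equiv\Psi(\zeta)+\Psi_1(\zeta')\pmod{p^{r+r'}}.
\end{equation}

Put $r=N-3c=2c+2$. Suppose that $p^r$ divides $\zeta$ and that $\Psi(\zeta)\in p^n\cR$, with $n\geq N-c$. By \eqref{surj} there is $\zeta'$ divisible by $p^{n-2c}$ with $\Psi_1(\zeta')\equiv-\Psi(\zeta)$ modulo $p^{n+1}$. We have $n-2c\geq r$ and $r+n-2c>n$. So \eqref{taylor} gives $\Psi(\zeta+\zeta')\in p^{n+1}\cR$.

Starting from $\zeta=0$ and passing to the limit, we get a zero $(a,g,z)$ of $\Psi$ which is divisible by $p^r$. Then $\xi'=\tilde\xi+\kappa(\exp a)$ and $P'=\tilde P+a$, together with $g^0+g$ and $z$, have the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifting}]
Take $(\xi',P')$, $g$ and $z$ as in Lemma \ref{newton}. The proper formal curve $\fC_z$ and its map to $\fX$ are algebraizable. Let $C_z\to\cX_K$ be the generic fiber.

\medskip\noindent\emph{Step 1: global torsors.}
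Fix $n\geq1$. The points $\exp\gamma_x(g)$ become divisible by $p^n$ over the ring of integers $\cO'$ of a finite extension of $K$. Their Kummer torsors of level $n$ are then trivial.

On $H_x$ take the Kummer torsor of the exponential of \eqref{function}. On any other sheet $y''$ over $x$, take that of $\exp g_{x,y''}$. By Construction \ref{handle}, these torsors become isomorphic to $\xi'_n=\kappa(\exp P')_n$ over $\cO'\{\{t\}\}$. So $\xi'_n$ extends to a $\cG[p^n]$-torsor on the part of $\fC_z\otimes\cO'$ over $\fX^o$.

Pass to the generic fiber over $\Cp$, and push out along $\UU\to\WW$. Over $\fX'\cap\fX^g\setminus\{x_0\}$ take instead the torsor which Lemma \ref{analytic} attaches to $P'$. The two opens cover $\fX$, and the torsors agree on the overlap. By the comparison theorem for proper schemes (\cite[Thm.~3.7.2]{Hub}), we get a class
\[
\theta_n\in H^1(C_{z,\bar K},(T\otimes_{\cO_E}\WW)/p^n).
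\]

\medskip\noindent\emph{Step 2: restriction to a disc.}
After an unramified extension, choose an $\cO$-point $x$ of $\fX'\cap\fX^g\cap\fX^*$ over which $f$ splits, with parameter $t$. By condition (b), there is a sheet over $x$ on which $dP$ is non-zero modulo $p^{c+1}$. On this sheet $dP'\neq0$. Let $\Delta$ be the disc $|t|\leq|p|$ in it. Let $C$ be the normalization of the irreducible component of $C_z$ which contains $\Delta$. It is finite over $\cX_K$. For a sheaf $\mathbb V$ write
\[
H(\mathbb V)=\varprojlim_nH^1(\Delta_{\Cp},\mathbb V/p^n).
\]
The extension $\kappa(\exp P')$ is defined over $\cO$. So it gives a $G_K$-invariant class $\theta\in T\otimes_{\cO_E}H(\UU)$.

This class is not torsion. Suppose that $p^j\theta=0$. Then for every $n$, the torsor of $p^n$-th roots of $\exp(p^jP')$ has a section over $\Delta_{\Cp}$. The torsor is finite over the integrally closed ring $\cO_{\Cp}\langle t/p\rangle$, so this section is integral. Pulling back invariant differentials shows that $p^jdP'$ is divisible by $p^n$ over this ring, for all $n$. This contradicts $dP'\neq0$.

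\medskip\noindent\emph{Step 3: conclusion.}
The class $\theta$ gives a non-zero equivariant map $(V_pG)^*\to H(\UU)[1/p]$. It is injective, as $V_pG$ is irreducible.

The kernel of $H(\UU)\to H(\WW)$ is a quotient of $H^0(\Delta_{\Cp},\WW/\UU)$, and hence a subquotient of the stalk $\WW_x$. By Definition \ref{coeff}, its irreducible constituents are Tate twists of unramified representations. The representation $(V_pG)^*$ is not of this form, since $G$ is neither \'etale nor multiplicative. So $(V_pG)^*$ embeds into $H(\WW)[1/p]$.

For each $n$, the image of $\theta$ in $H^1(\Delta_{\Cp},(T\otimes\WW)/p^n)$ is the restriction of $\theta_n$. The groups $H^1(C_{\bar K},(T\otimes\WW)/p^n)$ are finite, so the preimages can be chosen compatibly in $n$. Hence $(V_pG)^*$ is contained in the image of the equivariant map
\[
H^1(C_{\bar K},\WW)[1/p]\longrightarrow H(\WW)[1/p].\qedhere
\]
\end{proof}

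\subsection{Applications}

\begin{cor}\label{formal-groups}
Let $G$ be a one-dimensional formal group of finite height over $\cO$. Then $V_pG$ comes from geometry if and only if the roots of the characteristic polynomial of the Frobenius of $G_k$ are Weil numbers.
\end{cor}
\begin{proof}
The isocrystal of $G_{\bar k}$ is simple. So $V_pG$ is irreducible over $\Q_p$. Frobenius lies in a division algebra and is therefore semisimple. Now apply Theorem \ref{main}.
\end{proof}

\begin{ex}\label{example}
Let $b\in\Z_p$ be the root of $X^2-X-p^2$ which is divisible by $p^2$. Equip $\Q_p^2$ with an operator $\varphi$ with characteristic polynomial $X^2-(b/p)X+p$, and with any line as $\mathrm{Fil}^1$. This is $D_{\mathrm{cris}}$ of $V=(V_pG)^*$, for a one-dimensional formal group $G$ of height two over $\Z_p$.

Both conjugates of $b/p$ are real and have absolute value at most $3/2$. So the eigenvalues $\mu_1,\mu_2$ are Weil numbers of weight one. The $p\mu_i$ are the roots of $X^2-bX+p^3$, so they are integral. By Theorem \ref{main}, $V(-1)$ is a subquotient of $H^3$ of a smooth projective $\Q_p$-scheme.

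However, $V$ is not in the tensor category generated by abelian varieties, even over a finite extension. At a place where $b$ is a unit, $\mu_1/\mu_2$ has valuation $\pm3$, so it is not a root of unity. The line $\mathrm{Fil}^1$ is not an eigenline of $\varphi$. Hence $V$ is not potentially a sum of characters, and the Lie algebra of its image contains $\mathfrak{sl}_2$. If $V$ were generated by $H^1(A)$, the Galois module $\mathfrak{sl}_2$ would be a subquotient of $\End H^1(A)=H^1(A)^{\otimes2}(1)$. Then $p\mu_1/\mu_2$ and $p\mu_2/\mu_1$ would both be integral, which is false.
\end{ex}

\begin{rmk}
Theorem \ref{main}(1) also applies to the irreducible crystalline representation of $G_{\Q_p}$ with weights $0,1$ and eigenvalues $\sqrt p$ and $\lambda\sqrt p$. So an irreducible representation which comes from geometry need not be pure.
\end{rmk}

We next allow higher Hodge--Tate weights. Let $V$ be a semisimple de Rham representation, and let $H$ be the identity component of the Zariski closure of its image. Each embedding $K\to\Qpb$ gives a conjugacy class of Hodge--Tate cocharacters of $H$.

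\begin{defn}
We say that $V$ is of \emph{abelian Hodge--Tate type} if there are a surjection of connected reductive groups $\tilde H\to H$ whose kernel is a central torus, and irreducible representations $W_1,\ldots,W_r$ of $\tilde H$, such that:
\begin{itemize}
\item the sum of the $W_i$ is faithful on the derived group of $\tilde H$;
\item all Hodge--Tate cocharacters act on the $\End(W_i)$ with weights in $\{-1,0,1\}$.
\end{itemize}
\end{defn}

This definition involves no condition on the Frobenius. An orthogonal representation with weights $(-1,0,\ldots,0,1)$ at every embedding is of abelian Hodge--Tate type. One takes for $\tilde H$ the preimage of $H$ in $\mathrm{GSpin}$, and for the $W_i$ the constituents of the Clifford algebra.

\begin{thm}\label{abelian-type}
A semisimple de Rham representation of abelian Hodge--Tate type with semisimple Frobenius comes from geometry if and only if its Frobenius eigenvalues are Weil numbers.
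\end{thm}
\begin{proof}
Assume that the eigenvalues of $V$ are Weil numbers. We may enlarge $K$, so that $G_K$ maps to $H$. By the lifting theorem of Wintenberger, Conrad and Patrikis for quotients by central tori (\cite{Pat}), this map has a de Rham lift to $\tilde H$. So each $W_i$ becomes an irreducible de Rham representation.

The representation $\End(W_i)$ lies in the tensor category generated by $V$. Hence the Frobenius of $W_i$ is semisimple, and the ratios of its eigenvalues are Weil numbers. After twisting by conjugates of Lubin--Tate characters, $W_i$ has weights in $\{0,1\}$.

Every rational number $s\in[0,1]$ is the slope of a Weil number, once $K$ is large enough. For $s\leq1/2$, the roots of $X^2-q^sX+q$ have slopes $s$ and $1-s$. So after an unramified twist, one eigenvalue of $W_i$ is a Weil number, and then all of them are. By Theorem \ref{main}, these twists of the $W_i$ come from geometry.

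In the same way, a de Rham character whose Frobenius is a Weil number is a product of such characters with weights in $\{0,1\}$ and of their inverses. So it comes from geometry.

Every irreducible summand of $V$ is a summand of $W\otimes\chi$, where $W$ is a tensor product of the twisted $W_i$ and their duals, and $\chi$ is a de Rham character. The Frobenius of $\chi$ is a ratio of Weil numbers. We conclude by Lemma \ref{formal}.
\end{proof}

Finally we return to crystalline local systems.

\begin{cor}\label{families}
Let $\cX$ be a smooth projective $\cO$-scheme with geometrically connected fibers. Let $\mathbb L$ be a crystalline $\Z_p$-local system on $\cX_K$ with Hodge--Tate weights in $\{m,m+1\}$. Assume that the semisimplification of the fiber of $\mathbb L$ at one closed point of $\cX_K$ comes from geometry. Then the same is true at every closed point at which Frobenius is semisimple.
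\end{cor}
\begin{proof}
The local system $\mathbb L$ has an associated convergent $F$-isocrystal on $\cX_k$, whose fibers are the isocrystals $D_{\mathrm{cris}}$ of the fibers of $\mathbb L$ (\cite{GR}). After enlarging $K$, the specializations of the two points in question are rational, and they lie on a smooth projective geometrically connected curve. On this curve the $F$-isocrystal is overconvergent.

Each of its irreducible constituents over $\Qpb$ is a constant twist of one with determinant of finite order. By the theorems of Abe and Lafforgue (\cite[Thm.~4.2.2]{Abe}, \cite[Thm.~VII.6]{Laf}), all Frobenius eigenvalues of the latter are Weil numbers. By Lemma \ref{formal}(4) applied at the first point, the twisting constants are Weil numbers too. So the eigenvalues at the second point are Weil numbers, and Theorem \ref{main} applies.
\end{proof}

\end{document}
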